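\documentclass[12pt,reqno,a4paper]{amsart}
\title[$\gamma$-vectors of flag spheres]{Vertex links and an upper bound theorem for the $\gamma$-vectors of flag spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{conjecture}[proposition]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\res}{res}
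\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
We bound the $\gamma$-polynomial of a flag homology sphere over $\F_2$ from above in terms of the $\gamma$-polynomials of its vertex links. It follows that $\gamma_k\le\binom{\gamma_1}{k}$ for all $k$, as the Nevo--Petersen Conjecture predicts, and we determine the cases of equality. This proves the upper bound conjecture for flag $(d-1)$-spheres, in its $\gamma$-vector form, when there are at most $5d/2$ vertices and when $d=6$. Our inequality is the second in a sequence. The first says that the $\gamma$-polynomial dominates that of each vertex link, so the conjectures of Gal and of Charney and Davis hold for these spheres.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Br\"and\'en \cite{branden} showed that the $W$-polynomial of a graded poset is a non-negative combination of the polynomials $t^i(1+t)^{d-2i}$. He deduced the Charney--Davis Conjecture for those spheres of Reiner and Welker \cite{rw} that are flag. The coefficients in such an expansion are now called $\gamma$-numbers, and one would like to know which sequences of them occur for flag spheres in general. In this paper we ask how large they can be.

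All simplicial complexes are finite. A complex is {\em flag} if every set of pairwise adjacent vertices is a face. By a {\em $(d-1)$-sphere} we mean a $(d-1)$-dimensional complex $\Delta$ in which the link $\lk\sigma$ of each face $\sigma$, the empty face included, has the $\F_2$-homology of a sphere of dimension $d-1-|\sigma|$. This covers all triangulations of spheres and all homology spheres over $\Z$. The $h$-polynomial of $\Delta$ is symmetric, and the {\em $\gamma$-polynomial} $\gamma(\Delta;z)=\sum_k\gamma_k(\Delta)z^k$ is defined by
$$
h(\Delta;t)=\sum_{k=0}^{\lfloor d/2\rfloor}\gamma_k(\Delta)\,t^k(1+t)^{d-2k}.
$$
The number of vertices is $2d+\gamma_1$, and every face number is a non-negative combination of the $\gamma_k$. The $\gamma$-polynomial is multiplicative under joins and unchanged by suspension. For a cycle of length $a+4$ it is $1+az$. Our reference for face rings is \cite{stanley}.

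\begin{conjecture}[Gal, \cite{gal}]\label{galconj}
If $\Delta$ is a flag sphere then $\gamma_k(\Delta)\ge0$ for all $k$.
\end{conjecture}

The case $d=2k$ is the Charney--Davis Conjecture \cite{cd}, proved for $d=4$ by Davis and Okun \cite{do}. Karu \cite{karu} proved Conjecture \ref{galconj} for barycentric subdivisions. See \cite{cfl,nz} for recent accounts. Chudnovsky and Nevo \cite{cn} proposed the stronger inequality $\gamma_k(\Delta)\ge\gamma_k(\lk v)$ for each vertex $v$. Upper bounds are predicted by the following conjecture.

\begin{conjecture}[Nevo--Petersen, \cite{np}]\label{npconj}
The $\gamma$-vector of a flag sphere is the $f$-vector of a balanced simplicial complex.
\end{conjecture}

Let $\binom{\ell}{k}_r$ be the coefficient of $z^k$ in $(1+a_1z)\cdots(1+a_rz)$, where the $a_i$ are non-negative integers with sum $\ell$ that differ by at most one. No other choice of non-negative integers with sum $\ell$ gives a larger coefficient. Conjecture \ref{npconj} implies
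\begin{equation}\label{ubc}
\gamma_k(\Delta)\le\binom{\gamma_1(\Delta)}{k}_{\lfloor d/2\rfloor}.
\end{equation}
This is the $\gamma$-vector form of the upper bound conjecture for flag spheres. It says that a join of cycles of nearly equal length, suspended if $d$ is odd, is extremal. In particular one expects
\begin{equation}\label{binom}
\gamma_k(\Delta)\le\binom{\gamma_1(\Delta)}{k}.
\end{equation}

Conjecture \ref{npconj} is known for $d\le5$ and for several families of spheres, see \cite{np,npt}. Labb\'e and Nevo \cite{ln} proved \eqref{binom} for $k=2$ and for $k\ge\gamma_1-1$, and described extremal cases. The weaker form of \eqref{ubc} that concerns face numbers was proved by Adamaszek and Hladk\'y \cite{ah} for even $d$ and sufficiently many vertices, and by Zheng \cite{zheng} for $d=6$.

Our main inequality is that, coefficientwise,
\begin{equation}\label{zykov}
\gamma(\Delta;z)\le(1-z)\,\gamma(\lk v;z)+z\sum_u\gamma(\lk u;z)
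\end{equation}
for every flag sphere $\Delta$ and vertex $v$. The sum is over the vertices $u\ne v$ that are not adjacent to $v$. We prove it by exhibiting each coefficient of the difference as the normalized Euler characteristic of a complex whose cohomology lies in a single degree. This is in the spirit of the $\ell^2$-homology program of Davis and Okun \cite{do}. The vanishing comes from squaring in characteristic two, an idea that Papadakis and Petrotou \cite{papa} used for Lefschetz properties. Here it is combined with Steenrod's products \cite{steenrod}, as in Smith theory.

In Section \ref{generic} we construct the coefficients of the complexes, and in Section \ref{vanishing} we prove the vanishing theorem. In Section \ref{gamma} we derive a sequence of inequalities. The first is that of Chudnovsky and Nevo, which gives Conjecture \ref{galconj}, and the second is \eqref{zykov}. In Section \ref{upper} we deduce \eqref{binom} for all flag spheres, and \eqref{ubc} when $\gamma_1\le d/2$ or $d=6$. Section \ref{pentagons} treats equality in \eqref{binom}. We do not prove Conjecture \ref{npconj}, nor \eqref{ubc} in general.

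\section{A generic module}\label{generic}

Fix a flag $(d-1)$-sphere $\Delta$ with $d\ge1$. Let $K$ be the algebraic closure of $\F_2$. Let $R=K[\Delta]$ be the face ring, with variables $x_v$ and graded maximal ideal $\m$. Put
$$
E=K[s_1,\dots,s_{d+1},e_1,\dots,e_d]/(e_1^2,\dots,e_d^2),\qquad A=\bigoplus_{a\ge0}R_a\otimes E_a,
$$
where all variables have degree one. Introduce non-commuting symbols $p_{vj}$ and $q_{vi}$ of degree one, and set
$$
\xi_j=\sum_vx_vp_{vj},\qquad\eta_i=\sum_vx_vq_{vi},\qquad\partial=\sum_js_j\xi_j+\sum_ie_i\eta_i.
$$
Let $U$ be the algebra generated by these symbols, subject to the relations which say that $\partial^2=0$ in $A\otimes U$. Thus $U$ is the quadratic dual of $A$.

There is one relation for each monomial of $A_2$. The monomial $x_v^2s_j^2$ gives $p_{vj}^2=0$, and every other relation is a sum of commutators. Hence $U$ is a Hopf algebra with primitive generators. It acts on tensor products of modules diagonally, and the generators act on a dual module by their transposes.

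\begin{lemma}\label{koszul}
Let $E'$ be the quotient of $E$ by some of its variables, let $j\ge0$, and let $N_a=R_a\otimes E'_{a+j}$. Then the complex
$$
\cdots\longrightarrow N_2^*\otimes U\longrightarrow N_1^*\otimes U\longrightarrow N_0^*\otimes U
$$
with differential $\partial$ is exact at $N_a^*\otimes U$ for every $a>0$.
\end{lemma}

\begin{proof}
We use standard facts from \cite[Chapters 2 and 3]{pp}. The algebras $R$ and $E$ have quadratic monomial relations, so they are Koszul \cite{froberg}. The $E$-module $E'$ has a linear resolution, and so has its truncation $E'_{\ge j}$. Segre products of Koszul algebras are Koszul, and Segre products of modules with linear resolutions have linear resolutions. Hence $A$ is Koszul, and $N$ has a linear resolution over $A$ starting in degree zero. The homology at $N_a^*\otimes U_i$ is the part of $\Ext^i_A(N,K)$ of internal degree $i+a$, which vanishes for $a>0$.
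\end{proof}

A {\em matrix complex} $\GG$ is a finite sequence of matrices over $U$ whose consecutive products vanish. Evaluating it on a module $M$ gives a complex $\GG(M)$. If $M$ has finite dimension, the {\em normalized rank} of a matrix on $M$ is its rank divided by $\dim M$. Any choice of scalars for the $q_{vi}$, together with $p_{vj}=0$, defines a one-dimensional $U$-module, which we call a {\em character}.

\begin{proposition}\label{module}
Given finitely many matrix complexes $\GG$, there are a field $L\supset K$ and a non-zero $U\otimes L$-module $M$ of finite dimension over $L$ with the following properties.
\begin{itemize}
\item[(a)] $M\cong M^*$.
\item[(b)] $U_{>r}$ annihilates $M\otimes_LM$ for large $r$.
\item[(c)] The normalized rank of any matrix on $M$ is at least its rank on any character.
\item[(d)] Let $M_r=M\otimes U/U_{>r}$. For every $r$ and each of the given $\GG$, the map $\GG(M_r)\to\GG(M)$ is surjective on cohomology.
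\end{itemize}
\end{proposition}

\begin{proof}
Let $\g$ be the graded Lie algebra generated by the $p_{vj}$ and $q_{vi}$, subject to the commutator relations of $U$ and to $(\operatorname{ad}p_{vj})^2=0$. The elements $p_{vj}^2$ are central in the enveloping algebra $\mathcal U(\g)$, and $U=\mathcal U(\g)/(p_{vj}^2)$. Let $\h$ be the ideal of $\g$ spanned by the $q_{vi}$ and $\g_{\ge2}$, and let $g_1,g_2,\dots$ be a homogeneous basis of $\h$.

For $\nu\ge1$ put $U^{(\nu)}=\mathcal U(\g/\g_{>\nu})/(p_{vj}^2)$, and let $Q>\nu$ be a power of two. The elements $g_i^Q$ with $\deg g_i\le\nu$ are central and primitive. By the Poincar\'e--Birkhoff--Witt theorem (PBW) they generate a polynomial ring over which $U^{(\nu)}$ is free of finite rank. Let $M^{(\nu)}$ be the generic fiber of $U^{(\nu)}$, and let $\rho_\nu$ denote normalized rank on $M^{(\nu)}$. It does not depend on $Q$.

The generic fiber of $\mathcal U(\h/\g_{>\nu})$ is a finite-dimensional domain, hence a division ring. As a right vector space over it, $M^{(\nu)}$ has dimension $2^\pi$, where $\pi$ is the number of the $p_{vj}$. So $\rho_\nu$ takes values in $2^{-\pi}\Z$. We can therefore choose $\nu$ to maximize the sum of $\rho_\nu$ over all the matrices in the given complexes. Let $M=M^{(\nu)}$, let $L$ be the fraction field of the polynomial ring, and let $\lambda_i\in L$ be the scalar by which $g_i^Q$ acts on $M$. Thus $\lambda_i=0$ if $\deg g_i>\nu$.

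(a) The associated graded algebra of $M$ for the PBW filtration is a truncated polynomial algebra. Hence the coefficient $\kappa$ of the top monomial is a Frobenius form on $M$. Reversal of words, $y\mapsto\bar y$, fixes $\g$, so it is an $L$-linear anti-automorphism of $M$. The bilinear form $\kappa(\bar yy')$ is non-degenerate, and the generators are self-adjoint for it.

(b) On $M\otimes_LM$ the element $g_i^Q$ acts as $2\lambda_i=0$, and $\g_{>\nu}$ acts as zero. So $U$ acts through a finite-dimensional graded quotient.

(c) For a character $\psi$, the substitution $g\mapsto g+\psi(g)$ is an automorphism of $U^{(\nu)}$. It identifies the fiber at $g_i^Q=\psi(g_i)^Q$ with the connected graded algebra $U^{(\nu)}/(g_i^Q)$. That fiber is therefore filtered by copies of $\psi$. The rank of a matrix on a filtered module is at least the sum of its ranks on the quotients, and the rank on any fiber is at most the generic rank.

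(d) Choose $\nu'\ge\max(\nu,r)$ and a power of two $Q'>\max(Q,\nu')$. Consider the fiber
$$
M'=(U^{(\nu')}\otimes L)\big/\big(g_i^{Q'}-\lambda_i^{Q'/Q}\big).
$$
We get from $M'$ to $M$ by dividing out first the $g_i$ of degree greater than $\nu$, in order of decreasing degree, and then the elements $g_i^Q-\lambda_i$. At each step the element $y$ to be divided out is central, and by PBW the algebra is free over some $L[y]/(y^k)$. Hence $M'$ is filtered by copies of $M$, with $M'\to M$ as the top quotient.

It follows that the normalized rank of a matrix on $M'$ lies between $\rho_\nu$ and $\rho_{\nu'}$. By the choice of $\nu$ it equals $\rho_\nu$ for each of the given matrices. So the dimensions of the cohomology groups are additive along the filtration, and the long exact sequence shows that $\GG(M')\to\GG(M)$ is surjective on cohomology. The defining relations of $M'$ hold on $M_r$. Therefore $M'\to M$ factors through $M_r$, by $1\mapsto1\otimes1$.
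\end{proof}

\section{The cohomology of a face ideal}\label{vanishing}

From now on scalars are extended to $L$. Let $1\le m\le d+1$, put $s_j=0$ for $j>m$, and let $\PP$ be the projective space with coordinates $s_1,\dots,s_m$. Throughout this section and the next,
$$
n=d+m-1.
$$
For a finitely generated graded $R$-module $N$ and $w\in\Z$ we define a complex of vector bundles on $\PP$, with differential $\partial$, by
$$
\CC_{m,w}(N)^a=\bigoplus_{I\subseteq\{1,\dots,d\}}N_a\,e_I\otimes M\otimes\OO(a+w-|I|),\qquad e_I=\prod_{i\in I}e_i.
$$
Its hypercohomology is denoted $H^b_{m,w}(N)$. The construction is exact in $N$, and
\begin{equation}\label{shift}
H^b_{m,w}(N)=H^{b+1}_{m,w-1}(N(-1)).
\end{equation}

For a face $\sigma$ let $x_\sigma=\prod_{v\in\sigma}x_v$, and let $R_\sigma$ be the face ring of the closed star of $\sigma$. It is Gorenstein of dimension $d$, and its canonical module is the ideal $x_\sigma R\cong R_\sigma(-|\sigma|)$.

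We now fix $M$. In a bounded range of degrees the hypercohomology can be computed with the truncated Koszul complex on high powers of the $s_j$ in place of the \v Cech complex. So the dual of $H^b_{m,w}(x_\sigma R)$, taken with coefficients $M^*$, is a cohomology group of $\GG(M)$ for a matrix complex $\GG$, naturally in $M$. We apply Proposition \ref{module} to these complexes, for all $\sigma$ and $m$, all $|w|\le d+1$ and all $0\le b\le 2d$.

For a polynomial $h=\sum_ah_at^a$ put
$$
\chi_{m,w}(h)=\sum_a(-1)^ah_a\,\chi\big(\PP,\OO(a+w-d)\big).
$$

\begin{lemma}\label{dual}
Let $\sigma$ be a face with $c$ vertices. The groups $H^b_{m,w}(x_\sigma R)$ vanish unless $0\le b\le n$, and their Euler characteristic is $\dim M\cdot\chi_{m,w}(t^ch(\lk\sigma;t))$. Moreover
$$
H^b_{m,w}(x_\sigma R)^*\cong H^{n+c-b}_{m,\,d-m-c-w}(x_\sigma R).
$$
\end{lemma}

\begin{proof}
The $\eta_i$ are endomorphisms of $x_\sigma R\otimes M$ that commute with each other and with the $\xi_j$. For a suitable character they become a linear system of parameters. By Proposition \ref{module}(c), applied in each degree, their Koszul complex is a resolution of
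$$
B=(x_\sigma R\otimes M)/(\eta_1,\dots,\eta_d).
$$
Thus $B$ has Hilbert series $\dim M\cdot t^ch(\lk\sigma;t)$. Filtering by $a-|I|$ shows that $\CC_{m,w}(x_\sigma R)$ is quasi-isomorphic to the complex with terms $B_a\otimes\OO(a+w-d)$ and differential $\sum_js_j\xi_j$. This gives the first two claims.

The Koszul complex is a free resolution of $B$ over the Gorenstein ring $R_\sigma$, and it is self-dual by Proposition \ref{module}(a). Local duality gives $B_a^*\cong B_{d+c-a}$, compatibly with the $\xi_j$. Now apply Serre duality on $\PP$.
\end{proof}

\begin{theorem}\label{vanish}
Let $\sigma$ be a face with $c$ vertices, and let $d-m-c\le2w\le2d$. Then $H^b_{m,w}(x_\sigma R)=0$ whenever $2b>n+c$.
\end{theorem}

\begin{proof}
Suppose that there is a non-zero class in such a degree $b$. We write its coefficients in $M^*$. Let $S=R\otimes L[s_1,\dots,s_m]$. The {\em weight} of a monomial is its degree in the $s_j$ and $e_i$ minus its degree in the $x_v$.

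{\em Step 1: a polynomial representative.} A twist $a+w-|I|\le-m$ occurs only if
$$
a+m-1\le d-1-w\le(n+c-1)/2<b.
$$
Hence the class is represented by a cocycle $f=x_\sigma f_0$ of $x$-degree $b$ and weight $w$ which is a polynomial in the $s_j$ and $e_i$. The coefficients of $f_0$ lie in $R_\sigma\otimes M^*$, and $\partial f_0=0$.

{\em Step 2: cochains with supports.} Cover the open subset $\{s\ne0\}$ of $\Spec S$ by the sets $\{s_j\ne0\}$ and the sets $\{x_vs_j\ne0\}$, and order the cover. Let $(C,\delta)$ consist of the \v Cech cochains that vanish on every tuple made up of sets of the second kind only. It computes cohomology with supports in $\{x=0\}$. In the same way $C\otimes_RR_\sigma$ is quasi-isomorphic to
\begin{equation}\label{supports}
H^d_\m(R_\sigma)[-d]\otimes\bigoplus_{j\in\Z}R\Gamma(\PP,\OO(j)).
\end{equation}
The part of $H^n(C)$ of $x$-degree $0$ and $s$-degree $-m$ is the line $H^d_\m(R)_0\otimes(s_1\cdots s_m)^{-1}$. Choose a functional $\res$ on $C$ that is supported in these three degrees, vanishes on coboundaries, and is non-zero on this line.

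Steenrod's products $\cup_i$ on $C$ are $S$-bilinear of degree $-i$ and satisfy
\begin{equation}\label{cup}
\delta(\alpha\cup_i\beta)=\delta\alpha\cup_i\beta+\alpha\cup_i\delta\beta+\alpha\cup_{i-1}\beta+\beta\cup_{i-1}\alpha,
\end{equation}
with $\cup_{-1}=0$. For an $n$-cochain $\zeta$, the product $\zeta\cup_n\zeta$ is its pointwise square, so on cohomology it is the Frobenius map. Face rings are Frobenius split, and hence Frobenius is injective on $H^d_\m(R)_0$. For a cocycle $\zeta\in C^n$ of $x$-degree $0$ and weight $-m$ we get
\begin{equation}\label{frob}
\res(\zeta)\ne0\quad\Longrightarrow\quad\res(s_1\cdots s_m\,\zeta\cup_n\zeta)\ne0.
\end{equation}

{\em Step 3: a dual cocycle.} Let $\Lambda(e)=L[e_1,\dots,e_d]/(e_i^2)$. Let $\ZZ(M)$ be the part of weight $d-m-w$ of $C\otimes_RR_\sigma\otimes\Lambda(e)\otimes M$. Its differential is $\delta+\partial$, and it is graded by \v Cech degree plus $x$-degree. For $\varphi\in\ZZ(M)$ define $\varphi\cdot f\in C$ by multiplying, pairing $M$ with $M^*$, and taking the coefficient of $e_1\cdots e_d$.

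By \eqref{supports}, local duality and Serre duality, $H^{n-b}(\ZZ(M))$ is naturally dual to $H^b_{m,w}(x_\sigma R)$ with coefficients $M^*$, and the pairing with $f$ is $\res(\varphi\cdot f)$. Choose a cocycle $\varphi$ of degree $n-b$ with $\res(\varphi\cdot f)\ne0$.

By Proposition \ref{module}(d) the class of $\varphi$ lifts to every $\ZZ(M_r)$. The cohomology groups have finite dimension, so the lifts can be chosen compatibly. The maps $\ZZ(M_{r+1})\to\ZZ(M_r)$ are onto, so there is a compatible sequence of cocycles $\varphi_r\in\ZZ(M_r)$ lifting $\varphi$.

{\em Step 4: an exact complex.} Take two copies $e'$, $e''$ of the variables $e$. Let $\DD$ be the part of $S\otimes\Lambda(e',e'')$ of weight
$$
\omega=2w+m+c\ge d,
$$
graded by $x$-degree. Let $\widehat B=\varprojlim M_r\otimes_LM_r$. The spaces $\DD_a^*\otimes\widehat B$ form a complex with differential $D=\partial'+\partial''$, where $\partial'$ uses $e'$ and the first tensor factor, and $\partial''$ uses $e''$ and the second. The involution $\tau$ that exchanges the two copies commutes with $D$. We claim that this complex is exact in all degrees $a>0$.

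Filter $\Lambda(e_i',e_i'')$ by the ideals $(e_i'+e_i'')\subset(e_i',e_i'')\subset(1)$. On the first ideal $e_i'$ and $e_i''$ act in the same way, and it is a copy of $\Lambda(e_i)$ generated in degree one. The other two quotients are one-dimensional, in degrees one and zero. Taking the product over $i$ gives a finite filtration of $\DD$. Since $\omega\ge d$, each quotient is a module $N$ as in Lemma \ref{koszul}, and on $N^*\otimes\widehat B$ the differential is $\partial$ for the diagonal action of $U$.

By Proposition \ref{module}(b), $\widehat B$ has a finite filtration whose quotients are copies of $\prod_r(U\otimes U)_r$. Since $U$ is a Hopf algebra, $U\otimes U$ is a free graded module for the diagonal action. So $N^*\otimes(U\otimes U)$ is exact for $a>0$ by Lemma \ref{koszul}, and the same holds for the product of its homogeneous components. The claim follows.

{\em Step 5: squaring.} For $i\ge0$ and $y\in\DD$, let $X_i(y)\in\widehat B$ be obtained by applying $\res$ to the coefficient of $e_1'\cdots e_d'e_1''\cdots e_d''$ in
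$$
y\,x_\sigma\big(\varphi_r(e')\cup_i\varphi_r(e'')\big)
$$
and passing to the limit over $r$. Counting degrees gives $X_i\in\DD^*_{2b-n-c+i}\otimes\widehat B$. Thus every $X_i$ has positive degree. By \eqref{cup},
$$
DX_0=0,\qquad DX_i=(1+\tau)X_{i-1}.
$$
Since $(1+\tau)^2=0$, Step 4 yields in succession elements $Y_0,Y_1,\dots,Y_n$ with
$$
DY_i=X_i+(1+\tau)Y_{i-1},\qquad Y_{-1}=0.
$$
Project them from $\widehat B$ to $M\otimes M$. The element
$$
\Phi=s_1\cdots s_m\,x_\sigma\,f_0(e')\otimes f_0(e'')\in\DD_{2b-c}\otimes M^*\otimes M^*
$$
is a $\tau$-invariant cocycle. Pairing the equation for $i=n$ with $\Phi$ gives $\langle X_n,\Phi\rangle=0$.

On the other hand, bilinearity gives
$$
\langle X_n,\Phi\rangle=\res\big(s_1\cdots s_m\,(\varphi\cdot f)\cup_n(\varphi\cdot f)\big).
$$
Here $\varphi\cdot f=\sum_j\zeta_j$, where $\zeta_j\in C^j$ is a cocycle of $x$-degree $n-j$ and weight $-m$, and $\res(\zeta_n)\ne0$. By \eqref{cup} the mixed terms $\zeta_j\cup_n\zeta_{j'}+\zeta_{j'}\cup_n\zeta_j$ are coboundaries. Among the terms $\zeta_j\cup_n\zeta_j$, only the one with $j=n$ has \v Cech degree $n$. So $\langle X_n,\Phi\rangle\ne0$ by \eqref{frob}, a contradiction.
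\end{proof}

\begin{corollary}\label{between}
Let $\sigma$ be a face with $c$ vertices, and let $-m-c\le w\le d$. If $H^b_{m,w}(x_\sigma R)\ne0$, then $2b$ lies in the closed interval with endpoints $n+c$ and $2(d-w)-1$.
\end{corollary}

\begin{proof}
By the duality in Lemma \ref{dual} it is enough to prove vanishing when $2b$ exceeds both endpoints. If $2w\ge d-m-c$ this is Theorem \ref{vanish}. Otherwise $2b>2(d-w)-1\ge n+c+1$, and we use descending induction on $w$. Multiplication by $s_m$ gives an exact sequence
$$
H^{b-1}_{m-1,w+1}(x_\sigma R)\longrightarrow H^b_{m,w}(x_\sigma R)\longrightarrow H^b_{m,w+1}(x_\sigma R),
$$
in which the first term is absent if $m=1$. Both outer terms vanish by induction.
\end{proof}

\section{The $\gamma$-polynomial of a flag sphere}\label{gamma}

Fix a vertex $v$, and let $W$ be the set of vertices other than $v$ that are not adjacent to $v$. For $j\ge0$ put
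$$
G_j(z)=\sum_{\sigma}\gamma(\lk\sigma;z),
$$
where the sum is over the faces $\sigma\subseteq W$ with $j$ vertices. Thus $G_0=\gamma(\Delta)$. Define Laurent polynomials $T_j$ by $T_{-1}=0$, $T_0=\gamma(\lk v)$ and
\begin{equation}\label{rec}
T_{j-1}+T_j+zT_{j+1}=G_j\qquad(j\ge0).
\end{equation}
For the icosahedron, for example, $G_0=1+6z$, $G_1=6+6z$, $G_2=10$ and $G_3=5$. We get $T_0=1+z$, $T_1=T_2=5$ and $T_j=0$ for $j\ge3$.

\begin{theorem}\label{main}
For every flag sphere $\Delta$ and every vertex $v$, each $T_j$ with $j\ge1$ is a polynomial with non-negative coefficients.
\end{theorem}

\begin{proof}
Let $F_c=\bigoplus x_\sigma R$, summed over the faces $\sigma\subseteq W$ with $c$ vertices. Since $\Delta$ is flag, $R_v=R/(x_u:u\in W)$. The inclusions of ideals give a finite complex
\begin{equation}\label{taylor}
\cdots\longrightarrow F_2\longrightarrow F_1\longrightarrow F_0\longrightarrow R_v\longrightarrow0.
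\end{equation}
It is exact, since in the multidegree of a monomial whose support meets $W$ it is the augmented chain complex of a non-empty simplex.

Let $Z_j$ be the image of $F_j$, and let $h(Z_j)$ be $(1-t)^d$ times its Hilbert series. Put $\theta_j(t)=(1+t)^{d-1-j}\,T_j\big(t/(1+t)^2\big)$. Then \eqref{rec} becomes
$$
\theta_{j-1}+(1+t)\theta_j+t\theta_{j+1}=\sum_\sigma h(\lk\sigma;t).
$$
From $Z_0=R_v$ and the sequences $0\to Z_{j+1}\to F_j\to Z_j\to0$ we get by induction
\begin{equation}\label{hz}
h(Z_j)=t^j(\theta_{j-1}+\theta_j).
\end{equation}
Since $Z_j$ vanishes in degrees below $j$, no $\theta_j$ has a pole at $0$. So $T_j$ is a polynomial, and by \eqref{rec} its degree is at most $(d-1-j)/2$.

Fix $j\ge1$ and $k\ge1$ with $2(k-1)\le d-1-j$. We shall show that the coefficient of $z^{k-1}$ in $T_j$ is non-negative. Take
$$
m=d+2-j-2k,\qquad w=k-1,\qquad b_0=d-k.
$$
Then $1\le m\le d+1$ and $n=2b_0+1-j$. For a face with $c$ vertices the endpoints in Corollary \ref{between} are $2b_0+1+c-j$ and $2b_0+1$.

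Suppose that $H^b_{m,w}(Z_j)\ne0$. The part of \eqref{taylor} to the left of $Z_j$ shows that $H^{b+c-j}_{m,w}(F_c)\ne0$ for some $c\ge j$. Hence $2(b+c-j)\le2b_0+1+c-j$, and so $b\le b_0$.

The part to the right of $Z_j$ leaves two possibilities. The first is that $H^{b-(j-1-c)}_{m,w}(F_c)\ne0$ for some $c<j$. Then $2b\ge2b_0+(j-1-c)$. The second is that $H^{b-j}_{m,w}(R_v)\ne0$. By \eqref{shift} this group is $H^{b-j+1}_{m,w-1}(x_vR)$, so $2(b-j+1)\ge n+1$, that is, $2b\ge2b_0+j$. In both cases $b\ge b_0$.

The cohomology of $Z_j$ thus lies in degree $b_0$ alone. By Lemma \ref{dual} and additivity,
\begin{equation}\label{sign}
(-1)^{d-k}\chi_{m,w}(h(Z_j))\ge0.
\end{equation}
Taking finite differences of the polynomial $\chi(\PP,\OO(a))=\binom{a+m-1}{m-1}$ gives
$$
\chi_{m,w}\big(t^{c+i}(1+t)^{d-c-2i}\big)=(-1)^{d-i}\binom{w-i+\varepsilon}{\varepsilon},\qquad\varepsilon=2(i-k)+c-j+1,
$$
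where the right side is zero if $\varepsilon<0$. For $c=j$ the binomial coefficient is $\binom{i-k}{2(i-k)+1}$, which is always zero. For $c=j-1$ it is $\binom{i-k-1}{2(i-k)}$, which is $1$ if $i=k$ and zero otherwise.

In \eqref{hz}, the summand $t^j\theta_{j-1}$ is a combination of terms with $c=j$. The summand $t^j\theta_j$ is a combination of terms with $c=j-1$, in which the $i$th term carries the coefficient of $z^{i-1}$ in $T_j$. So the left side of \eqref{sign} is the coefficient of $z^{k-1}$ in $T_j$.
\end{proof}

\begin{corollary}\label{twosided}
For every flag sphere $\Delta$ and every vertex $v$ we have, coefficientwise,
$$
0\le\gamma(\lk v;z)\le\gamma(\Delta;z)\le(1-z)\,\gamma(\lk v;z)+z\sum_{u\in W}\gamma(\lk u;z).
$$
In particular Conjecture \ref{galconj} holds.
\end{corollary}

\begin{proof}
The last two differences are $zT_1$ and $z^2T_2$. Links of flag spheres are flag spheres, so the first inequality follows by induction on $d$.
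\end{proof}

\section{The upper bound}\label{upper}

We apply Corollary \ref{twosided} at a vertex with a largest link. This device goes back to Zykov's proof of Tur\'an's theorem \cite{zykov}, and Frohmader \cite{frohmader} used it for the face numbers of flag complexes.

Fix $k\ge1$, and choose $v$ so that $\gamma_{k-1}(\lk v)$ is as large as possible. Write $\ell=\gamma_1(\Delta)$ and $\gamma_1(\lk v)=\ell-a$. Then $0\le a\le\ell$, and counting vertices gives $|W|=a+1$. Hence
\begin{equation}\label{step}
\gamma_k(\Delta)\le\gamma_k(\lk v)+a\,\gamma_{k-1}(\lk v).
\end{equation}

\begin{theorem}\label{ubt}
Let $\Delta$ be a flag $(d-1)$-sphere with $2d+\ell$ vertices. Then for all $k$,
$$
\gamma_k(\Delta)\le\binom{\ell}{k},\qquad\text{and}\qquad\gamma_k(\Delta)\le\binom{\ell}{k}_{d-3}\ \text{ if }d\ge5.
$$
\end{theorem}

\begin{proof}
The first bound is clear for $d=0$. By \eqref{step} and induction on $d$,
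\begin{equation}\label{pascal}
\gamma_k(\Delta)\le\binom{\ell-a}{k}+a\binom{\ell-a}{k-1}\le\binom{\ell}{k}.
\end{equation}
The middle term counts the $k$-subsets of an $\ell$-set that have at most one element in a fixed $a$-subset.

For $d=5$ the second bound says that $4\gamma_2\le\ell^2$. This is due to Gal \cite{gal}, and we recall why it holds. An Artinian reduction of $R$ is Koszul, so the series $1/h(\Delta;-t)$ has non-negative coefficients. By Pringsheim's theorem $h$ has a real zero $-\rho$ of least modulus, and $\rho\le1$ by symmetry. If $\rho<1$ then $1+\ell z+\gamma_2z^2$ has a real zero, as required. If $\rho=1$ then all zeros of $h$ have modulus one, so $h_1\le d$. Then $\ell=0$, and $\gamma_2\le0$ by the first bound.

For $d>5$, induction and \eqref{step} give
$$
\gamma_k(\Delta)\le\binom{\ell-a}{k}_{d-4}+a\binom{\ell-a}{k-1}_{d-4}.
$$
The right side is the coefficient of $z^k$ in a product of $d-3$ factors $1+a_iz$ with $\sum a_i=\ell$. So it is at most $\binom{\ell}{k}_{d-3}$.
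\end{proof}

\begin{corollary}
The bound \eqref{ubc} holds for every flag $(d-1)$-sphere with at most $5d/2$ vertices, and for every flag $5$-sphere. In these cases a join of $\lfloor d/2\rfloor$ cycles of nearly equal length, suspended if $d$ is odd, maximizes all the $\gamma$-, $h$- and $f$-numbers among flag $(d-1)$-spheres with the same number of vertices.
\end{corollary}

\begin{proof}
If $\ell\le d/2$ then $\binom{\ell}{k}_{\lfloor d/2\rfloor}=\binom{\ell}{k}$. If $d=6$ then $d-3=d/2$.
\end{proof}

\begin{corollary}
Let $P$ be a naturally labeled graded poset whose Reiner--Welker sphere is flag. Then the coefficients $a_i$ in Br\"and\'en's expansion of the $W$-polynomial of $P$ satisfy $a_i\le\binom{a_1}{i}$.
\end{corollary}

\section{A characterization of joins of pentagons}\label{pentagons}

Call $\Delta$ {\em pentagonal} if it is a join of pentagons and $0$-spheres, where the empty join is allowed. With $\ell$ pentagons its $\gamma$-polynomial is $(1+z)^\ell$. The following theorem extends the description of extremal cases in \cite{ln} to all $k$.

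\begin{theorem}
Let $\Delta$ be a flag sphere with $\gamma_1(\Delta)=\ell$, and let $2\le k\le\ell$. Then $\gamma_k(\Delta)=\binom{\ell}{k}$ if and only if $\Delta$ is pentagonal.
\end{theorem}

\begin{proof}
We show by induction on $d$ that $\Delta$ is pentagonal if equality holds for some $k$ with $2\le k\le\ell$, or if $\ell\le1$. In the first case choose $v$ as in Section \ref{upper}. Equality in \eqref{pascal} forces $a\le1$ and $\gamma_k(\lk v)=\binom{\ell-a}{k}$. In the second case choose any $v$; again $a=\ell-\gamma_1(\lk v)\le1$. We shall use the fact that a sphere has no proper subcomplex which is a sphere of the same dimension.

Suppose that $a=0$, so that $W=\{u\}$. Each facet of $\lk v$ lies in one facet of $\Delta$ not containing $v$. Since $\Delta$ is flag, the extra vertex of that facet is $u$. So $\Delta$ is the suspension of $\lk v$, and induction applies to $\lk v$.

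Suppose that $a=1$, so that $W=\{u,u'\}$. Since $G_3=0$, Theorem \ref{main} and \eqref{rec} give $T_2=T_3=0$, and hence $T_1=G_2$. The constant term of $T_1$ is $a=1$. Therefore $\{u,u'\}$ is an edge, and its link $\Gamma$ satisfies
$$
\gamma(\Delta;z)=\gamma(\lk v;z)+z\,\gamma(\Gamma;z).
$$
We claim that $\gamma_1(\Gamma)\ge\ell-1$. This is clear if $\ell=1$. Otherwise $\gamma_{k-1}(\Gamma)=\binom{\ell-1}{k-1}$, and the claim follows from Theorem \ref{ubt}.

Thus $\Gamma$, which is an induced sphere of codimension one in $\lk v$, misses at most two vertices of $\lk v$. By Alexander duality it misses exactly two, and they are not adjacent. The link in $\lk v$ of either of them is contained in $\Gamma$, and hence equals $\Gamma$. So each of the five vertices outside $\Gamma$ is adjacent to all of $\Gamma$, and $\Delta$ is the join of $\Gamma$ with a pentagon.

Now $\gamma(\Gamma)=\gamma(\lk v)$ and $\gamma_1(\Gamma)=\ell-1$. If $\ell\le2$ the induction hypothesis applies to $\Gamma$ at once. If $\ell\ge3$, then $\Gamma$ attains the bound at both $k-1$ and $k$. One of these indices lies between $2$ and $\ell-1$, so the hypothesis applies again.
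\end{proof}

\begin{thebibliography}{99}

\bibitem{ah}
M.~Adamaszek and J.~Hladk\'y.
\newblock Upper bound theorem for odd-dimensional flag triangulations of manifolds.
\newblock {\em Mathematika}, 62:909--928, 2016.

\bibitem{branden}
P.~Br\"and\'en.
\newblock Sign-graded posets, unimodality of $W$-polynomials and the Charney--Davis conjecture.
\newblock {\em Electron. J. Combin.}, 11(2):R9, 2004.

\bibitem{cd}
R.~Charney and M.~Davis.
\newblock The Euler characteristic of a nonpositively curved, piecewise Euclidean manifold.
\newblock {\em Pacific J. Math.}, 171:117--137, 1995.

\bibitem{cn}
M.~Chudnovsky and E.~Nevo.
\newblock Induced equators in flag spheres.
\newblock arXiv:1908.08727.

\bibitem{cfl}
B.~Coron, L.~Ferroni, and S.~Li.
\newblock Matroid analogues of Gal's conjecture.
\newblock arXiv:2604.04550.

\bibitem{do}
M.~W. Davis and B.~Okun.
\newblock Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups.
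\newblock {\em Geom. Topol.}, 5:7--74, 2001.

\bibitem{froberg}
R.~Fr\"oberg.
\newblock Determination of a class of Poincar\'e series.
\newblock {\em Math. Scand.}, 37:29--39, 1975.

\bibitem{frohmader}
A.~Frohmader.
\newblock Face vectors of flag complexes.
\newblock {\em Israel J. Math.}, 164:153--164, 2008.

\bibitem{gal}
\'S.~R. Gal.
\newblock Real root conjecture fails for five- and higher-dimensional spheres.
\newblock {\em Discrete Comput. Geom.}, 34:269--284, 2005.

\bibitem{karu}
K.~Karu.
\newblock The $cd$-index of fans and posets.
\newblock {\em Compos. Math.}, 142:701--718, 2006.

\bibitem{ln}
J.-P. Labb\'e and E.~Nevo.
\newblock Bounds for entries of $\gamma$-vectors of flag homology spheres.
\newblock {\em SIAM J. Discrete Math.}, 31:2064--2078, 2017.

\bibitem{np}
E.~Nevo and T.~K. Petersen.
\newblock On $\gamma$-vectors satisfying the Kruskal--Katona inequalities.
\newblock {\em Discrete Comput. Geom.}, 45:503--521, 2011.

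\bibitem{npt}
E.~Nevo, T.~K. Petersen, and B.~E. Tenner.
\newblock The $\gamma$-vector of a barycentric subdivision.
\newblock {\em J. Combin. Theory Ser. A}, 118:1364--1380, 2011.

\bibitem{nz}
I.~Novik and H.~Zheng.
\newblock Lower bounds on the $g$-numbers of spheres without large missing faces.
\newblock arXiv:2604.16905.

\bibitem{papa}
S.~A. Papadakis and V.~Petrotou.
\newblock The characteristic 2 anisotropicity of simplicial spheres.
\newblock arXiv:2012.09815.

\bibitem{pp}
A.~Polishchuk and L.~Positselski.
\newblock {\em Quadratic algebras}.
\newblock University Lecture Series 37. American Mathematical Society, 2005.

\bibitem{rw}
V.~Reiner and V.~Welker.
\newblock On the Charney--Davis and Neggers--Stanley conjectures.
\newblock {\em J. Combin. Theory Ser. A}, 109:247--280, 2005.

\bibitem{stanley}
R.~P. Stanley.
\newblock {\em Combinatorics and commutative algebra}.
\newblock Birkh\"auser, second edition, 1996.

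\bibitem{steenrod}
N.~E. Steenrod.
\newblock Products of cocycles and extensions of mappings.
\newblock {\em Ann. of Math.}, 48:290--320, 1947.

\bibitem{zheng}
H.~Zheng.
\newblock The upper bound theorem for flag homology 5-manifolds.
\newblock arXiv preprint, 2018.

\bibitem{zykov}
A.~A. Zykov.
\newblock On some properties of linear complexes.
\newblock {\em Mat. Sbornik}, 24:163--188, 1949.

\end{thebibliography}

\end{document}
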